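\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[W$^*$-superrigidity for translation actions]
{Weak compactness, central states, and W$^*$-superrigidity for translation actions}
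\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated Zariski dense subgroup of a connected semisimple group over $\overline{\mathbb Q}$, for instance a higher rank lattice. We prove that if an ergodic probability measure preserving action $\Gamma\curvearrowright X$ has a free compact quotient, then $L^\infty(X)\rtimes\Gamma$ has a unique group measure space Cartan subalgebra. It follows that the translation actions $SL_n(\mathbb Z)\curvearrowright SL_n(\mathbb Z_p)$, $n\geqslant 3$, are virtually W$^*$-superrigid. It also follows that the translation action of any dense property (T) subgroup of a simply connected compact Lie group is W$^*$-superrigid, provided that the subgroup meets the center trivially. For finitely generated dense subgroups with algebraic entries of a center-free simple Lie group $G$, compact or not, we show that the factor $L^\infty(G)\rtimes\Gamma$ determines the inclusion $\Gamma<G$.
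\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A countable dense subgroup $\Gamma$ of a non-discrete locally compact second countable ({\it l.c.s.c.}) group $G$ acts on $G$ by left multiplication. This {\it translation action} is free and ergodic, and it preserves the left Haar measure. In \cite{Io14}, A. Ioana asked how much of the pair $\Gamma<G$ can be reconstructed from the orbits, and found that the answer is often all of it. Among simply connected groups, a strongly ergodic translation action is determined by its orbit equivalence relation. Under property (T) one can even list all free actions, of all countable groups, which have the same orbits. For compact $G$, this orbit equivalence superrigidity goes back to \cite{Io08,Fu09}.

The factor $L^\infty(G)\rtimes\Gamma$ is a coarser invariant than the equivalence relation, and recovering actions from their factors is a central aim of S. Popa's deformation/rigidity theory. Once orbit equivalence superrigidity is known, the missing step is the uniqueness of the group measure space Cartan subalgebra \cite{PV09}. For compact actions, this step has been carried out for groups that have some form of negative curvature or are weakly amenable \cite{OP07,OP08,Pe09,CS11,PV12,BIP18}. The W$^*$-superrigidity theorems of \cite{DV21} for dense subgroups of Lie groups also rely on rank one geometry.

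None of this applies to the basic examples $SL_n(\mathbb Z)<SL_n(\mathbb Z_p)$, $n\geqslant 3$, and $SO_n(\mathbb Z[1/5])<SO_n(\mathbb R)$, $n\geqslant 5$, in which the acting groups are higher rank lattices. The strongest result known to us in this setting is due to R. Boutonnet, A. Ioana and J. Peterson \cite{BIP18}, who proved the uniqueness of the {\it weakly compact} Cartan subalgebra. Their theorem compares two compact actions, but it does not address isomorphisms with the factor of an arbitrary action. The W$^*$-superrigidity of Bernoulli and Gaussian actions of higher rank lattices \cite{Io10,Bo12} depends on deformations which are specific to those actions. Very recently, the W$^*$-superrigidity of property (T) lattices themselves was announced in \cite{OA26}. The announced results concern twisted group factors, and we do not use them.

In this paper we prove the missing uniqueness theorem, in every rank. It holds for all compact actions, and for all their extensions, and the acting group does not have to be a lattice. We first fix some terminology.

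\subsection{Cartan subalgebras and a class of linear groups}
A maximal abelian subalgebra $B$ of a II$_1$ factor $M$ is a {\it Cartan subalgebra} if its normalizer generates $M$. It is a {\it group measure space Cartan subalgebra} if $M=B\rtimes\Lambda$ and $B=L^\infty(Y)$, for a free ergodic probability measure preserving ({\it p.m.p.}) action $\Lambda\curvearrowright Y$ of a countable group. Two factors are {\it stably isomorphic} if they become isomorphic after tensoring with $\mathbb B(\ell^2)$. Two ergodic actions are {\it stably orbit equivalent} (SOE) if their orbit equivalence relations have isomorphic restrictions to non-null sets. For free actions, this happens exactly when some isomorphism between corners of the two factors matches the canonical Cartan subalgebras \cite{FM77}.

A p.m.p. action is {\it compact} if the acting group has compact closure in the automorphism group of the probability space. Compact actions are {\it weakly compact} in the sense of N. Ozawa and S. Popa \cite{OP07}; see Section \ref{wc}.

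\begin{definition}
Let $\mathcal A$ be the class of finitely generated groups which admit a homomorphism with finite kernel and Zariski dense image into $\mathbf G(\overline{\mathbb Q})$, for some non-trivial connected semisimple algebraic group $\mathbf G$ over $\overline{\mathbb Q}$.
\end{definition}

\begin{example}\label{examples} The class $\mathcal A$ contains the following groups.
\begin{enumerate}
\item The groups $SL_n(\mathbb Z[S^{-1}])$, for $n\geqslant 2$ and a finite set of primes $S$, and all their finitely generated Zariski dense subgroups.
\item All lattices in connected simple Lie groups with finite center and real rank at least two, by G. Margulis' arithmeticity theorem \cite{Ma91}.
\item All finitely generated dense subgroups $\Gamma$ of connected semisimple Lie groups with finite center which have {\it algebraic entries}. This means that the matrices of $\Ad(\Gamma)$ have algebraic entries in some basis of the Lie algebra.
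\item All dense property (T) subgroups of non-trivial compact connected Lie groups (see Lemma \ref{Talg}).
\end{enumerate}
\end{example}

\subsection{Uniqueness of the group measure space decomposition}

\begin{main}[Uniqueness of Cartan subalgebras]\label{thmA}
Let $\Gamma\in\mathcal A$ and let $\Gamma\curvearrowright X$ be an ergodic p.m.p. action which has a free weakly compact quotient. For instance, let it be any free ergodic compact action.

Then every group measure space Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $L^\infty(X)$.
\end{main}

If $\Gamma$ is a lattice in a center-free simple Lie group of higher rank, then all its non-atomic ergodic p.m.p. actions are free \cite{SZ94}. For such $\Gamma$, Theorem \ref{thmA} applies to every ergodic action whose maximal compact quotient is infinite.

Our second result allows amplifications, as well as non-compact groups $G$.

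\begin{main}[From factors to orbits]\label{thmB}
Let $G$ be a non-discrete l.c.s.c. group and $\Gamma<G$ a dense subgroup which belongs to $\mathcal A$. Let $\Lambda$ be any countable group, and let $\Lambda\curvearrowright Y$ be either a free ergodic p.m.p. action or a translation action.

Then $L^\infty(G)\rtimes\Gamma$ and $L^\infty(Y)\rtimes\Lambda$ are stably isomorphic if and only if the actions $\Gamma\curvearrowright G$ and $\Lambda\curvearrowright Y$ are SOE.
\end{main}

\subsection{W$^*$-superrigidity for translation actions}
We call two p.m.p. actions {\it virtually conjugate} if they become conjugate after passing to finite index subgroups and to suitable ergodic components of these subgroups.

\begin{main}[W$^*$-superrigidity]\label{thmC}
Let $G$ be an infinite compact metrizable group and $\Gamma<G$ a countable dense subgroup with property (T). Let $\Lambda\curvearrowright Y$ be any free ergodic p.m.p. action of any countable group such that $L^\infty(Y)\rtimes\Lambda\cong L^\infty(G)\rtimes\Gamma$.
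\begin{enumerate}
\item If $G$ is a simply connected Lie group and $\Gamma\cap Z(G)=\{e\}$, then $\Lambda\curvearrowright Y$ is conjugate to $\Gamma\curvearrowright G$.
\item If $G$ is profinite and $\Gamma\in\mathcal A$, then $\Lambda\curvearrowright Y$ is virtually conjugate to $\Gamma\curvearrowright G$.
\end{enumerate}
\end{main}

Part (2) covers $SL_n(\mathbb Z)\curvearrowright SL_n(\mathbb Z_p)$ for all $n\geqslant 3$. Part (1) has no arithmetic hypothesis. It covers, for example, the torsion-free finite index subgroups of the preimage of $SO_n(\mathbb Z[1/5])$ in $Spin(n)$, for $n\geqslant 5$.

\begin{remark}
Semisimplicity cannot be omitted from the definition of $\mathcal A$. The profinite action of the property (T) group $\mathbb Z^n\rtimes SL_n(\mathbb Z)$, $n\geqslant 3$, on $\mathbb Z_p^n$ satisfies neither the conclusion of Theorem \ref{thmA} nor that of Theorem \ref{thmC} (see \cite{OP08} and \cite[Section 5.5]{PV09}).
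\end{remark}

\subsection{Applications to non-compact groups}
Theorem \ref{thmB} turns the classification results of \cite{Io14} into classifications of factors.

\begin{mcor}\label{corD}
Let $G$ be a connected simple Lie group with trivial center and $\Gamma<G$ a finitely generated dense subgroup with algebraic entries. Let $H$ be any non-trivial connected Lie group with trivial center and $\Lambda<H$ any countable dense subgroup.

Then $L^\infty(G)\rtimes\Gamma$ and $L^\infty(H)\rtimes\Lambda$ are stably isomorphic if and only if some topological isomorphism $G\rightarrow H$ maps $\Gamma$ onto $\Lambda$.
\end{mcor}

For compact $G$, this is within reach of the methods of \cite{BIP18}.

\begin{mcor}\label{corE}
For $n\geqslant 2$ and a finite nonempty set of primes $S$, put $M_{n,S}=L^\infty(SL_n(\mathbb R))\rtimes SL_n(\mathbb Z[S^{-1}])$.

These II$_\infty$ factors are pairwise non-isomorphic. If $n\geqslant 3$, then no II$_1$ corner of $M_{n,S}$ arises from a free ergodic p.m.p. action of a countable group.
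\end{mcor}

\begin{remark}
Our method has two limitations. It does not treat arbitrary Cartan subalgebras, and for this reason the action of $\Lambda$ in Theorem \ref{thmB} cannot be an arbitrary infinite measure preserving action. It also gives no information on group measure space decompositions for weakly mixing actions, such as $SL_n(\mathbb Z)\curvearrowright\mathbb T^n$.
\end{remark}

\subsection{Comments on the proofs}
Every abelian subalgebra of a II$_1$ factor $M$ admits a central state on $\mathbb B(L^2(M))$ which is normal on $M$. We call two subalgebras {\it linked} if such states can be chosen at norm distance less than $2$. We first prove that a weakly compact regular subalgebra is linked to every group measure space Cartan subalgebra (Theorem \ref{link}). We then prove that a Cartan subalgebra which is linked to $L^\infty(X)$ is conjugate to it (Theorem \ref{conj}). Semisimplicity is used only in the second step.

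The first step rests on the following property of the invariant measure $\nu$ of a maximal compact subgroup on a flag variety. The limit of $h\nu$, along a sequence of matrices $h$, is equivariant for left multiplication. In higher rank it is not invariant under right multiplication, as a proof of bi-exactness would require. But its {\it measure class} is invariant, and this class has a canonical representative. The limit measure yields one central state and the canonical representative yields the other. The two states are at distance less than $2$ because the two measures are equivalent.

Several ingredients come from earlier work. The description of the limit measures is due to H. Furstenberg and C. Moore \cite{Fur63,Mo64}, and Lemma \ref{furst} is a variant of Furstenberg's lemma \cite{Fur76}. The comultiplication attached to an unknown group measure space decomposition is from \cite{PV09}. The passage from weak compactness to central states on boundary algebras follows \cite{OP07,BIP18}. Our use of nuclearity and of biduals to handle non-normal states follows \cite{Oz03,DKP22}.

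\section{Preliminaries}

\subsection{Notation}\label{notation}
Until the end of Section \ref{secconj} we fix $\Gamma\in\mathcal A$, a free ergodic measure preserving action of $\Gamma$ on a non-atomic standard $\sigma$-finite measure space $(X,\mu)$, and a set $X_0\subset X$ with $\mu(X_0)=1$. We write
$$\tilde A=L^\infty(X),\qquad \tilde M=\tilde A\rtimes\Gamma,\qquad p=1_{X_0},\qquad A=\tilde Ap,\qquad M=p\tilde Mp.$$
Thus $M$ is a II$_1$ factor with trace $\tau$ and Cartan subalgebra $A$. Let $(u_g)_{g\in\Gamma}$ be the canonical unitaries of $\tilde M$ and put $w_g=pu_gp$. The norm closed span of the spaces $Aw_g$ is the weakly dense C$^*$-subalgebra $M_0=p(\tilde A\rtimes_r\Gamma)p$ of $M$.

For $f\in\ell^\infty(\Gamma)$, let $T_f$ be the operator on $L^2(\tilde M)=\bigoplus_hL^2(X)u_h$ which multiplies the summand indexed by $h$ by $f(h)$. It commutes with the left and right actions of $\tilde A$, so it preserves $L^2(M)$. If $(g\cdot f)(h)=f(g^{-1}h)$, then $u_gT_f=T_{g\cdot f}u_g$.

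The symbol $\odot$ denotes the algebraic tensor product, and {\it u.c.p.} means unital completely positive. A state $\psi$ is {\it $D$-central} if $\psi(dT)=\psi(Td)$ for all $d\in D$ and all $T$.

We will use S. Popa's conjugacy criterion (\cite[Theorem 2.1 and Corollary 2.3]{Po03} and \cite[Theorem A.1]{Po01}). It says that a Cartan subalgebra $B\subset M$ is unitarily conjugate to $A$ as soon as there is a finite set $F\subset\Gamma$ with
\begin{equation}\label{popa}
\inf_{b\in\mathcal U(B)}\;\sum_{g\in F}\|E_A(w_g^*b)\|_2^2>0.
\end{equation}

\subsection{Weak compactness}\label{wc}
\begin{definition}\cite{OP07}\label{defwc}
A trace preserving action $\sigma$ of a group $\mathcal G$ on an abelian tracial von Neumann algebra $(D,\tau)$ is {\it weakly compact} if there is a net of unit vectors $\eta_i\geqslant 0$ in $L^2(D)\otimes L^2(D)$ such that
\begin{enumerate}
\item $\|(u\otimes 1)\eta_i-(1\otimes u)\eta_i\|\rightarrow 0$ for $u\in\mathcal U(D)$,
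\item $\|(\sigma_v\otimes\sigma_v)\eta_i-\eta_i\|\rightarrow 0$ for $v\in\mathcal G$,
\item $\langle(d\otimes 1)\eta_i,\eta_i\rangle\rightarrow\tau(d)$ and $\langle(1\otimes d)\eta_i,\eta_i\rangle\rightarrow\tau(d)$ for $d\in D$.
\end{enumerate}
An abelian von Neumann subalgebra $D\subset M$ is a {\it weakly compact regular subalgebra} if it is normalized by a group $\mathcal G\subset\mathcal U(M)$ which generates $M$ and whose conjugation action on $D$ is weakly compact.
\end{definition}

We will meet two examples. If $X_0=X$ and $X\rightarrow X'$ is a weakly compact quotient, then $L^\infty(X')$ is such a subalgebra, with $\mathcal G=\{au_g\mid a\in\mathcal U(A),g\in\Gamma\}$. The second example is given by \cite[Proposition D]{Io14}: for every translation action of a countable group, and every set of finite positive Haar measure, the canonical Cartan subalgebra of the corresponding corner is a weakly compact regular subalgebra.

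\subsection{Extensions of homomorphisms}\label{bidual}
Let $M_1\subset M$ be a weakly dense unital C$^*$-subalgebra and $M_1\subset\mathcal D$ a unital inclusion of C$^*$-algebras. Let $z$ be the central projection of $M_1^{**}\subset\mathcal D^{**}$ for which the canonical surjection $M_1^{**}\rightarrow M$ restricts to an isomorphism on $M_1^{**}z$. The inverse of this isomorphism is a normal unital $*$-homomorphism
$$j:M\rightarrow z\mathcal D^{**}z,\qquad j(x)=xz\;\text{ for }x\in M_1.$$

\begin{lemma}\label{ext}
Assume that $\mathcal D$ is nuclear. Let $\Psi:M\rightarrow\mathcal Q$ be a normal unital $*$-homomorphism into a von Neumann algebra. If the restriction of $\Psi$ to $M_1$ extends to a u.c.p. map $\Theta:\mathcal D\rightarrow\mathcal Q$, then $\Psi$ extends to a u.c.p. map $\mathbb B(L^2(M))\rightarrow\mathcal Q$.
\end{lemma}

{\it Proof.} Let $\tilde\Theta:\mathcal D^{**}\rightarrow\mathcal Q$ be the normal extension of $\Theta$. By normality, its restriction to $M_1^{**}$ is the composition of $\Psi$ with the surjection $M_1^{**}\rightarrow M$. Hence $\tilde\Theta\circ j=\Psi$. Since $\mathcal D$ is nuclear, $\mathcal D^{**}$ is injective, and so is its corner $z\mathcal D^{**}z$. Therefore $j$ has a u.c.p. extension to $\mathbb B(L^2(M))$, which we compose with $\tilde\Theta$. \hfill$\blacksquare$

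Any such extension is $M$-bimodular, because $M$ lies in its multiplicative domain.

\subsection{Linear representations over local fields}\label{local}
Compose the homomorphism $\Gamma\rightarrow\mathbf G(\overline{\mathbb Q})$ with the adjoint representations of the simple factors of $\mathbf G$. As $\Gamma$ is finitely generated, all resulting matrices have entries in a ring of $S$-integers of a number field, with $S$ finite. This ring is discrete in a finite product of completions of the field. We thus obtain finitely many homomorphisms
$$\iota_l:\Gamma\rightarrow\mathbf H_l(k_l)\subset SL(V_l),\qquad 1\leqslant l\leqslant m,$$
with Zariski dense images. Here $k_l$ is a local field of characteristic zero, $\mathbf H_l$ is a connected absolutely simple adjoint $k_l$-group, and $V_l$ is its Lie algebra. Moreover,
\begin{equation}\label{proper}
\{g\in\Gamma\mid \|\iota_l(g)\|\leqslant R\text{ for all }l\}\;\text{ is finite, for every }R>0.
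\end{equation}

In the next two lemmas we fix $l$ and drop it from the notation. We put $H=\mathbf H(k)$ and choose a compatible metric $d$ on the projective space $\mathbb P(V)$.

\begin{lemma}\label{dich}
Assume that $\mu$ is finite or that $\Gamma\curvearrowright X$ is a translation action. Then at least one of the following holds.
\begin{enumerate}[(a)]
\item There is a measurable function $c:X\rightarrow[1,\infty)$ such that $\|\iota(g)\|\leqslant c(gx)c(x)$, for all $g\in\Gamma$ and almost all $x\in X$.
\item Let $(\lambda_x)_{x\in X_0}$ be any measurable field of nonzero finite measures on $\mathbb P(V)$ such that $\supp\lambda_{gx}=\iota(g)\supp\lambda_x$, for all $g\in\Gamma$ and almost all $x\in X_0\cap g^{-1}X_0$. Then, for almost all $x$, the support of $\lambda_x$ is not contained in a union of two hyperplanes.
\end{enumerate}
\end{lemma}

{\it Proof.} Consider a field as in (b). Let $Q(x)$ be the space of quadratic forms on $V$ which vanish on $\supp\lambda_x$. It is the kernel of the seminorm $q\mapsto\int|q(v)|\,\|v\|^{-2}\,\mathrm d\lambda_x([v])$, so it depends measurably on $x$. By ergodicity, $Q$ extends to an equivariant Borel map from an invariant conull subset of $X$ to the Grassmannian $\mathrm{Gr}$ of subspaces of quadratic forms. We discard the complement of this subset.

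Let $L<H$ be the pointwise stabilizer of the essential range of $Q$. It is Zariski closed in $H$ and normalized by $\iota(\Gamma)$. As $\mathbf H$ is simple and adjoint, either $L=H$ or $L=\{e\}$.

Suppose that $L=H$, so that almost every $Q(x)$ is $H$-invariant. Assume that, for such an $x$, the support of $\lambda_x$ lies in the union of the kernels of two nonzero linear forms $\ell_1,\ell_2$. If $[v]\in\supp\lambda_x$, then $\ell_1(hv)\ell_2(hv)=0$ for all $h\in H$. Since $\mathbf H$ is connected, one of the two factors vanishes identically. This contradicts the irreducibility of $V$. So the field satisfies the conclusion of (b).

It remains to prove (a) when $L=\{e\}$. Choose $x_1,x_2,\dots$ independently, according to a probability measure equivalent to $\mu$. Almost surely, the points $Q(x_i)$ are dense in the essential range. Their stabilizers then have trivial intersection, and by the descending chain condition finitely many of them already do. Thus, for some $n$, the $\Gamma$-invariant set
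$$E=\{(x_1,\dots,x_n)\in X^n\mid (Q(x_1),\dots,Q(x_n))\text{ has trivial stabilizer in }H\}$$
has positive measure. The action $H\curvearrowright\mathrm{Gr}^n$ is smooth \cite[Theorem 3.1.3]{Zi84}, so it has a Borel transversal. Consequently, its free part admits an $H$-equivariant Borel map to $H$. We obtain a Borel map $\phi:E\rightarrow H$ with $\phi(g\mathbf x)=\iota(g)\phi(\mathbf x)$.

If $\mu$ is finite, then $\phi_*(\mu^n|_E)$ is a nonzero finite measure on $H$ which is invariant under $\iota(\Gamma)$. A compact set $C$ carrying more than half of its mass satisfies $\iota(\Gamma)\subset CC^{-1}$, so (a) holds with $c$ constant.

If $X=G$ is a translation action, Fubini's theorem gives $t_1,\dots,t_n\in G$ for which $\{x\mid(xt_1,\dots,xt_n)\in E\}$ has positive measure. This set is $\Gamma$-invariant, hence conull. Putting $\phi_0(x)=\phi(xt_1,\dots,xt_n)$, we get $\iota(g)=\phi_0(gx)\phi_0(x)^{-1}$, and (a) follows. \hfill$\blacksquare$

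For $\delta>0$, let $\mathcal S_\delta$ be the weak$^*$ closed set of finite measures $\lambda$ on $\mathbb P(V)$ such that
$$\lambda(\{y\mid d(y,W_1\cup W_2)\geqslant\delta\})\geqslant\delta,\;\;\text{for all hyperplanes }W_1,W_2.$$

\begin{lemma}\label{furst}
\begin{enumerate}
\item A finite measure whose support is not contained in a union of two hyperplanes belongs to $\mathcal S_\delta$ for some $\delta>0$.
\item Fix $\delta>0$ and a finite measure $\lambda'$ on $\mathbb P(V)$. Consider the set of $h\in SL(V)$ for which some $\lambda\in\mathcal S_\delta$ satisfies $(h\lambda)(E)\leqslant\lambda'(E)+\delta/2$ for all Borel sets $E$. This set is bounded.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) Suppose that $\lambda\notin\mathcal S_{1/n}$ for all $n$. Along a subsequence, the pairs of hyperplanes which witness this converge to a pair $W_1,W_2$. Then every compact set disjoint from $W_1\cup W_2$ is $\lambda$-null.

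(2) Suppose that $h_n$ belongs to this set, with corresponding measure $\lambda_n$, and that $\|h_n\|\rightarrow\infty$. Along a subsequence, suitable scalar multiples of $h_n$ converge to a nonzero singular endomorphism $T$. Choose hyperplanes $W_1\supset\ker T$ and $W\supset\operatorname{im}T$, and an open neighborhood $O$ of $W$ with $\lambda'(O\setminus W)<\delta/2$. For large $n$, the map $h_n$ sends the compact set $\{y\mid d(y,W_1)\geqslant\delta\}$ into $O$. It therefore sends $\{y\mid d(y,W_1\cup h_n^{-1}W)\geqslant\delta\}$ into $O\setminus W$. This gives $\delta\leqslant(h_n\lambda_n)(O\setminus W)<\delta$, a contradiction. \hfill$\blacksquare$

\section{Limits of measures on flag varieties}

The following proposition is our substitute for bi-exactness.

\begin{proposition}\label{geom}
There exist a topologically amenable action of $\Gamma$ on a compact metrizable space $Z$, a compact metrizable space $\Omega$ with commuting continuous left and right actions of $\Gamma$, and a map $o:\Gamma\rightarrow\Omega$ with $o(ghg')=g\,o(h)\,g'$, such that the following holds.

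There are Borel maps $\omega\mapsto\nu_\omega$ and $\omega\mapsto\bar\nu_\omega$ from $\Omega$ to $\Prob(Z)$ which satisfy, for all $g\in\Gamma$ and $\omega\in\Omega$,
$$\nu_{g\omega}=g\nu_\omega,\qquad\bar\nu_{\omega g}=\bar\nu_\omega,\qquad\nu_\omega\text{ and }\bar\nu_\omega\text{ are equivalent.}$$
\end{proposition}

Let $k$ be a local field and $K<GL_n(k)$ the standard maximal compact subgroup. Let $\mathrm{Fl}$ be the space of complete flags in $k^n$ and $\nu$ its $K$-invariant probability measure. For a partial flag $q$, possibly trivial or complete, let $\mathrm{Fl}_q$ be the set of complete flags which refine $q$. This is the product of the flag varieties of the successive quotients of $q$. The stabilizer of $q$ in $K$ acts transitively on it, and we denote the invariant probability measure by $\nu^q$. The next lemma is classical \cite{Fur63,Mo64}, and we include its short proof.

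\begin{lemma}\label{flag}
Every sequence in $GL_n(k)$ has a subsequence $(h_i)$ for which there is a partial flag $q$ with the following property. For every $g\in GL_n(k)$, the measures $h_ig\nu$ converge weak$^*$ to a measure equivalent to $\nu^q$.
\end{lemma}

{\it Proof.} Write $h_i=\kappa_ia_i\kappa_i'$, where $\kappa_i,\kappa_i'\in K$ and $a_i=\operatorname{diag}(a_{i,1},\dots,a_{i,n})$ with $|a_{i,1}|\geqslant\dots\geqslant|a_{i,n}|$. We may assume that $\kappa_i\rightarrow\kappa$, $\kappa_i'\rightarrow\kappa'$, and $a_{i,r}/a_{i,s}\rightarrow t_{rs}\in k$ for all $r>s$. Divide $\{1,\dots,n\}$ into intervals by cutting between $s$ and $s+1$ whenever $t_{s+1,s}=0$. Then $t_{rs}\neq 0$ if and only if $r$ and $s$ lie in the same interval. Let $q_0$ be the corresponding standard partial flag and $z_0$ the standard complete flag.

Let $U$ be the group of lower unitriangular matrices and $U_0$ its block diagonal subgroup. The map $u\mapsto uz_0$ identifies $U$ with a conull subset of $(\mathrm{Fl},\nu)$, and $U_0$ with a conull subset of $(\mathrm{Fl}_{q_0},\nu^{q_0})$. In both cases the measure class becomes that of the additive Haar measure in the matrix entries.

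We have $a_iuz_0=(a_iua_i^{-1})z_0\rightarrow P(u)z_0$, where $P(u)\in U_0$ has entries $t_{rs}u_{rs}$ below the diagonal. In these coordinates $P:U\rightarrow U_0$ is a linear surjection. Hence it sends every probability measure equivalent to $\nu$ to one equivalent to $\nu^{q_0}$. Finally, $\kappa_i'g\nu$ converges in total variation to $\kappa'g\nu$, which is equivalent to $\nu$. By dominated convergence, $h_ig\nu\rightarrow\kappa P_*(\kappa'g\nu)$. So we can take $q=\kappa q_0$. \hfill$\blacksquare$

\subsection{Proof of Proposition \ref{geom}}
Let $Z$ be the product of the flag varieties of $V_1,\dots,V_m$, and let $\nu$ be the product of the measures considered above. The space $Z$ is the quotient of $\prod_lGL(V_l)$ by a closed solvable subgroup. By \eqref{proper}, $\Gamma$ maps onto a discrete subgroup of this product with finite kernel. Therefore $\Gamma\curvearrowright Z$ is topologically amenable \cite[Section 5.4]{BO08}.

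Let $\Gamma$ act on $\Prob(Z)^\Gamma$ by $(g\omega)_\gamma=g\omega_\gamma$ and $(\omega g)_\gamma=\omega_{g\gamma}$. Define $o(h)=(h\gamma\nu)_{\gamma\in\Gamma}$, let $\Omega$ be the closure of $o(\Gamma)$, and put $\nu_\omega=\omega_e$.

Let $\omega\in\Omega$. By Lemma \ref{flag}, there are partial flags $q_l(\omega)$ in $V_l$ such that {\it every} coordinate of $\omega$ is equivalent to $\bar\nu_\omega:=\bigotimes_l\nu^{q_l(\omega)}$. The flags $q_l(\omega)$ are determined by the support of any one coordinate. Hence they are Borel functions of $\omega$. They are unchanged by the right action, which only permutes the coordinates. \hfill$\blacksquare$

\section{Linked subalgebras}

\begin{definition}
Two von Neumann subalgebras $D_1,D_2\subset M$ are {\it linked} if there are states $\psi_1,\psi_2$ on $\mathbb B(L^2(M))$, both normal on $M$, such that $\psi_i$ is $D_i$-central and $\|\psi_1-\psi_2\|<2$.
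\end{definition}

\begin{theorem}\label{link}
Let $D\subset M$ be a weakly compact regular subalgebra. Let $B\subset M$ be either $A$ or a group measure space Cartan subalgebra.

Then $D$ and $B$ are linked.
\end{theorem}

{\it Proof.} If $B=A$, put $N=\mathbb C$ and $\Delta=\mathrm{id}$. Otherwise, write $M=B\rtimes\Lambda$ with canonical unitaries $(v_s)_{s\in\Lambda}$, put $N=M$, and let $\Delta(bv_s)=bv_s\otimes v_s$ be the comultiplication. In both cases $\Delta$ is a trace preserving embedding of $M$ into $\mathcal N=N\ovt M$, and
\begin{equation}\label{Bflat}
\Delta(B)\subset N\odot A.
\end{equation}
We write $\mathcal N_0=N\odot M_0$.

Let $\mathcal G$ and $(\eta_i)$ be as in Definition \ref{defwc}. Let $\mathcal H$ be the Hilbert space ultrapower of $L^2(N)\otimes L^2(\tilde M)\otimes L^2(D)$ along a cofinal ultrafilter on the index set. Bounded operators act on $\mathcal H$ coordinatewise. In particular, $\mathcal H$ carries left and right actions of $N\ovt\tilde M$, the operators $T_f$, and an action of $\mathbb B_0:=\mathbb B(L^2(D))$ on the last factor. The action of $\mathbb B_0$ commutes with all the others.

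Consider the unit vector $\eta=((\Delta\otimes\mathrm{id})\eta_i)_i\in\mathcal H$. Denote by $u^0\in\mathbb B_0$ the multiplication by $u\in D$, and by $\sigma_v\in\mathbb B_0$ the unitary given by conjugation by $v\in\mathcal G$. Definition \ref{defwc} yields
\begin{align}
\Delta(u)\eta&=u^0\eta, &&u\in\mathcal U(D),\label{e1}\\
\Delta(v)\eta&=\sigma_v^*(\eta\Delta(v)), &&v\in\mathcal G,\label{e2}\\
\langle x\eta,\eta\rangle&=\langle\eta x,\eta\rangle=\tau(x), &&x\in\mathcal N.\label{e3}
\end{align}
For \eqref{e3}, note that both inner products depend only on $E_{\Delta(D)}(x)$. In particular, $\|x\eta\|=\|\eta x\|=\|x\|_2$.

Let $\mathcal C\subset\mathbb B(\mathcal H)$ be the von Neumann algebra of operators which commute with $\mathbb B_0$ and with the right action of $\mathcal N_0$.

\vskip 0.05in
{\bf Claim 1.} We have $\langle S\Delta(b)\eta,\Delta(b)\eta\rangle=\langle S\eta,\eta\rangle$, for all $S\in\mathcal C$ and $b\in\mathcal U(M)$.

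{\it Proof of Claim 1.} For $W\in\mathbb B_0$ and $y\in\mathcal N_0$ we have $\langle SW^*(\eta y),\eta\rangle=\langle S\eta,W(\eta y^*)\rangle$. Both sides are $\|\cdot\|_2$-continuous in $y$, so this holds for all $y\in\mathcal N$. Take $y=\Delta(v)$ and $W=\sigma_v$, and apply \eqref{e2} to $v$ and to $v^*$. We get
$$\langle S\Delta(x)\eta,\eta\rangle=\langle S\eta,\Delta(x)^*\eta\rangle$$
for $x=v\in\mathcal G$. By linearity and $\|\cdot\|_2$-continuity, the same holds for all $x\in M$. The claim follows by applying this identity to $x=b$ and to the operator $\Delta(b)^*S\in\mathcal C$. \hfill$\square$

\vskip 0.05in
Next, we enlarge $\mathcal H$ by means of Proposition \ref{geom}. The representation $\phi\mapsto T_{\phi\circ o}$ of $C(\Omega)$ on $\mathcal H$ extends, by the spectral theorem, to a representation $\phi\mapsto[\phi]$ of the bounded Borel functions on $\Omega$. The operators $[\phi]$ commute with $\mathbb B_0$ and with the left and right actions of $N$ and $\tilde A$. By the uniqueness of spectral measures, this representation is covariant for both actions of $\Gamma$. In particular, $u_g[\phi]u_g^*=[\phi(g^{-1}\,\cdot)]$, and $[\phi]\in\mathcal C$ whenever $\phi$ is right $\Gamma$-invariant.

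Let $\mathcal F$ be the space of Borel functions $F:\Omega\times Z\rightarrow\mathbb C$ with $\sup_\omega\int|F(\omega,z)|^2\,\mathrm d\nu_\omega(z)<\infty$. For $F,F'\in\mathcal F$, define the bounded Borel function
$$(F|F')(\omega)=\int_ZF(\omega,z)\overline{F'(\omega,z)}\,\mathrm d\nu_\omega(z).$$
Let $\mathcal K$ be the Hilbert space obtained from $\mathcal F\odot\mathcal H$ and the positive semidefinite form $\langle F\otimes\xi,F'\otimes\xi'\rangle=\langle[(F|F')]\xi,\xi'\rangle$. We let $\mathbb B_0$ act on $\mathcal K$ through the second factor. For $f\in C(Z)$, $x\in N\odot\tilde A$ and $g\in\Gamma$, we define
\begin{gather*}
\pi(f)(F\otimes\xi)=fF\otimes\xi,\qquad\pi(x)(F\otimes\xi)=F\otimes x\xi,\\
\pi(u_g)(F\otimes\xi)=F(g^{-1}\,\cdot\,,g^{-1}\,\cdot)\otimes u_g\xi.
\end{gather*}
The operator $\pi(u_g)$ is unitary because $\nu_{g\omega}=g\nu_\omega$. We obtain a covariant representation of $\Gamma\curvearrowright\tilde A\otimes C(Z)$ which commutes with $\pi(N)$. Since $\Gamma\curvearrowright Z$ is amenable, the full and reduced crossed products of this action coincide and are nuclear \cite[Theorem 4.3.4]{BO08}. Thus $\pi$ is defined on the nuclear C$^*$-algebra
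$$\mathcal D=p\big((\tilde A\otimes C(Z))\rtimes_r\Gamma\big)p\supset M_0.$$
Let $\mathcal P\subset\mathbb B(\mathcal K)$ be the von Neumann algebra generated by all the operators $\pi(f)$, $\pi(x)$ and $\pi(u_g)$. It commutes with $\mathbb B_0$.

Choose a Borel function $r\geqslant 0$ on $\Omega\times Z$ such that $r(\omega,\cdot)^2=\mathrm d\bar\nu_\omega/\mathrm d\nu_\omega$ for every $\omega$. Define two isometries $J_1,J_2:\mathcal H\rightarrow\mathcal K$ by
$$J_1\xi=1\otimes\xi,\qquad J_2\xi=r\otimes\xi.$$
Both intertwine the actions of $\mathbb B_0$ and the left actions of $N\odot\tilde A$. In addition, $J_1$ intertwines the left actions of $\Gamma$, and hence those of $\mathcal N_0$. The function $(1|r)$ is strictly positive at every point of $\Omega$. Integrating it against the spectral measure of $\eta$ gives
\begin{equation}\label{overlap}
\langle J_1\eta,J_2\eta\rangle>0.
\end{equation}

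{\bf Claim 2.} We have $J_2^*\mathcal PJ_2\subset\mathcal C$.

{\it Proof of Claim 2.} The operators $\pi(f)\pi(x)\pi(u_g)$ span a weakly dense subspace of $\mathcal P$. By the definitions, $J_2^*\pi(f)\pi(x)\pi(u_g)J_2=[\phi]xu_g$, where
$$\phi(\omega)=\int_Zf(z)\,r(g^{-1}\omega,g^{-1}z)\,r(\omega,z)\,\mathrm d\nu_\omega(z).$$
Now $r(g^{-1}\omega,g^{-1}\,\cdot)^2$ is the density of $g\bar\nu_{g^{-1}\omega}$ with respect to $g\nu_{g^{-1}\omega}=\nu_\omega$. So $\phi(\omega)$ is the integral of $f$ against the geometric mean of the measures $g\bar\nu_{g^{-1}\omega}$ and $\bar\nu_\omega$. This geometric mean does not depend on the dominating measure used to compute it. Since $\bar\nu$ is right invariant, so is $\phi$. Hence $[\phi]xu_g\in\mathcal C$. \hfill$\square$

\vskip 0.05in
The representation $\pi$ of $\mathcal N_0$ need not extend normally to $\mathcal N$, so we pass to a corner. By \eqref{e3}, the vector $J_1\eta$ defines a normal tracial state on the weak closure of $\pi(\mathcal N_0)$, whose composition with $\pi$ is $\tau$. Its support $e$ is a central projection of this weak closure, and $eJ_1\eta=J_1\eta$. Being trace preserving, the map $x\mapsto\pi(x)e$ extends from $\mathcal N_0$ to a normal unital $*$-homomorphism
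$$\bar\pi:\mathcal N\rightarrow\mathcal Q:=e\mathcal Pe.$$
Moreover,
\begin{equation}\label{J1}
\bar\pi(x)J_1\eta=J_1(x\eta),\qquad x\in\mathcal N,
\end{equation}
because both sides are $\|\cdot\|_2$-isometric in $x$ and they agree on $\mathcal N_0$.

\vskip 0.05in
{\bf Claim 3.} The map $\Psi=\bar\pi\circ\Delta:M\rightarrow\mathcal Q$ extends to a u.c.p. map $\Phi:\mathbb B(L^2(M))\rightarrow\mathcal Q$.

{\it Proof of Claim 3.} Let $\mathcal Q_0=\bar\pi(N\otimes 1)'\cap\mathcal Q$. The u.c.p. map $T\mapsto e\pi(T)e$ sends $\mathcal D$ into $\mathcal Q_0$, and it agrees on $M_0$ with $x\mapsto\bar\pi(1\otimes x)$. By Lemma \ref{ext}, the latter homomorphism extends from $M$ to a u.c.p. map $\Phi_0:\mathbb B(L^2(M))\rightarrow\mathcal Q_0$. If $B=A$, we take $\Phi=\Phi_0$.

Suppose now that $M=B\rtimes\Lambda$. The C$^*$-algebra $M_0$ is exact, since it lies in $\mathcal D$. So $M$ is weakly exact, and hence so is its subalgebra $L\Lambda$. It follows that $\Lambda$ is exact (see \cite{Oz07} and \cite[Chapter 14]{BO08}). Thus $\Lambda$ acts amenably on the spectrum of $\ell^\infty(\Lambda)$, and the C$^*$-algebra $\mathcal D'=(B\otimes\ell^\infty(\Lambda))\rtimes_r\Lambda$ is nuclear and equal to the full crossed product.

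Let $\ell^\infty(\Lambda)$ act diagonally on $L^2(M)=\bigoplus_sL^2(B)v_s$. For $f\in\ell^\infty(\Lambda)$, the operator $\Phi_0(f)$ commutes with $\bar\pi(M\otimes 1)$, and in particular with $\Psi(B)$. By the bimodularity of $\Phi_0$,
$$\Psi(v_s)\Phi_0(f)\Psi(v_s)^*=\bar\pi(1\otimes v_s)\Phi_0(f)\bar\pi(1\otimes v_s)^*=\Phi_0(s\cdot f).$$
So $b\otimes f\mapsto\Psi(b)\Phi_0(f)$ is a $\Lambda$-equivariant u.c.p. map on $B\otimes\ell^\infty(\Lambda)$. Its Stinespring dilation is a covariant representation. Therefore $(b\otimes f)v_s\mapsto\Psi(b)\Phi_0(f)\Psi(v_s)$ defines a u.c.p. map $\mathcal D'\rightarrow\mathcal Q$. It agrees with $\Psi$ on $B\rtimes_r\Lambda$, and a second application of Lemma \ref{ext} proves the claim. \hfill$\square$

\vskip 0.05in
We can now define the two states. Put $\xi_1=J_1\eta$ and $\xi_2=eJ_2\eta$. By \eqref{overlap}, we have $\langle\xi_1,\xi_2\rangle>0$. Let
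$$\psi_i(T)=\|\xi_i\|^{-2}\langle\Phi(T)\xi_i,\xi_i\rangle,\qquad T\in\mathbb B(L^2(M)),\quad i\in\{1,2\}.$$
These states are normal on $M$. Vector states given by non-orthogonal unit vectors are at distance less than $2$, so $\|\psi_1-\psi_2\|<2$.

If $u\in\mathcal U(D)$, then \eqref{J1} and \eqref{e1} give $\Psi(u)\xi_1=u^0\xi_1$. The unitary $u^0$ commutes with $\mathcal Q$, so $\psi_1$ is $D$-central.

If $b\in\mathcal U(B)$, then \eqref{Bflat} gives $\Psi(b)\xi_2=eJ_2\Delta(b)\eta$. For $S\in\mathcal Q$, Claims 1 and 2 imply that
$$\langle S\Psi(b)\xi_2,\Psi(b)\xi_2\rangle=\langle J_2^*SJ_2\Delta(b)\eta,\Delta(b)\eta\rangle=\langle J_2^*SJ_2\eta,\eta\rangle=\langle S\xi_2,\xi_2\rangle.$$
Hence $\psi_2$ is $B$-central. \hfill$\blacksquare$

\section{From linking to unitary conjugacy}\label{secconj}

\begin{theorem}\label{conj}
Assume that $\mu$ is finite or that $\Gamma\curvearrowright X$ is a translation action. Let $A_0\subset A$ be a von Neumann subalgebra with $A_0'\cap M=A$.

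Then every Cartan subalgebra $B\subset M$ which is linked to $A_0$ is unitarily conjugate to $A$.
\end{theorem}

{\it Proof.} Let $\psi_1$ and $\psi_2$ be an $A_0$-central and a $B$-central state which witness the linking. By the Cauchy--Schwarz inequality, the functionals $y\mapsto\psi_i(yT)$ and $y\mapsto\psi_i(Ty)$ are normal on $M$, for every $T\in\mathbb B(L^2(M))$.

\vskip 0.05in
{\bf The first part of the proof.} We construct an $M$-bimodule which is generated both by its $A$-central vectors and by its $B$-central vectors.

Let $\mathcal D_e\subset\mathbb B(L^2(M))$ be the abelian C$^*$-algebra generated by $A$ and the operators $T_f$. Let $\mathcal D$ now denote the closed span of the spaces $\mathcal D_ew_g$. It is a C$^*$-algebra which contains $M_0$. For $S\in\mathcal D_e$, the normal functional $y\mapsto\psi_1(Sy)$ on $M$ is $A_0$-central, so it factors through $E_{A_0'\cap M}=E_A$. Thus $\psi_1$ vanishes on $\mathcal D_ew_g$ for $g\neq e$. As $\mathcal D_e$ is abelian, the restriction of $\psi_1$ to $\mathcal D$ is $A$-central.

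Let $z$ and $j:M\rightarrow z\mathcal D^{**}z$ be associated to $M_0\subset\mathcal D$ as in Section \ref{bidual}. Let $\tilde\psi_i$ be the normal extension of $\psi_i|_{\mathcal D}$ to $\mathcal D^{**}$. Since $\psi_i$ is normal on $M$, we have $\tilde\psi_i(z)=1$. For $T\in\mathcal D$ and $y\in M$ we have
$$\tilde\psi_i(j(y)T)=\psi_i(yT),\qquad\tilde\psi_i(Tj(y))=\psi_i(Ty),$$
because both sides are normal in $y$ and agree on $M_0$. As $\mathcal D$ is weak$^*$ dense in $\mathcal D^{**}$, it follows that $\tilde\psi_1$ is $j(A)$-central and $\tilde\psi_2$ is $j(B)$-central.

View the standard Hilbert space of $z\mathcal D^{**}z$ as an $M$-bimodule via $j$. Let $\zeta_1,\zeta_2$ be the vectors of the positive cone which represent $\tilde\psi_1,\tilde\psi_2$ \cite{Ha75}. By their uniqueness, $\zeta_1$ is $A$-central and $\zeta_2$ is $B$-central. They are not orthogonal, since $\|\zeta_1-\zeta_2\|^2\leqslant\|\psi_1-\psi_2\|<2$.

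If $\zeta$ is $B$-central and the unitary $v$ normalizes $B$, then $v\zeta=(v\zeta v^*)v$, where $v\zeta v^*$ is again $B$-central. So the closed right $M$-module generated by the $B$-central vectors is a sub-bimodule. The same holds for $A$. Note also that the projection onto any sub-bimodule preserves $A$-centrality and $B$-centrality.

Let $\zeta_0$ be the projection of $\zeta_1$ onto the sub-bimodule generated by the $B$-central vectors. It is nonzero and $A$-central. Let $\mathcal L$ be the closed span of $M\zeta_0M$. By the preceding remarks, the separable bimodule $\mathcal L$ is generated as a right $M$-module by its $A$-central vectors, and also by its $B$-central vectors.

Let $\Phi(f)\in\mathbb B(\mathcal L)$ be the compression of the left multiplication by $zT_fz$. Then $\Phi:\ell^\infty(\Gamma)\rightarrow\mathbb B(\mathcal L)$ is u.c.p., its range commutes with the left action of $A$ and the right action of $M$, and
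\begin{equation}\label{cov}
w_g\Phi(f)=\Phi(g\cdot f)w_g,\qquad g\in\Gamma.
\end{equation}

{\bf The second part of the proof.} We use $\mathcal L$ to show that the Fourier coefficients of the unitaries of $B$ concentrate uniformly on a finite subset of $\Gamma$.

Let $\mathcal E\subset\mathcal L$ be the space of $A$-central vectors. For $\zeta,\zeta'\in\mathcal E$, the normal functional $y\mapsto\langle\zeta y,\zeta'\rangle$ is $A$-central, so it factors through $E_A$. Hence $\mathcal L=\bigoplus_g\mathcal Ew_g$ is an orthogonal sum.

Disintegrate the $A$-module $\mathcal E$ over $X_0$. The map $\zeta\mapsto w_g\zeta w_g^*$ is a unitary from the part of $\mathcal E$ over $X_0\cap g^{-1}X_0$ onto the part over $X_0\cap gX_0$, and it covers the transformation $g$. By ergodicity, the dimension of the fibers is constant. So we may identify $\mathcal E=L^2(X_0;\mathcal V)$, for a nonzero separable Hilbert space $\mathcal V$. There are then measurable fields of unitaries $\rho(g,x)\in\mathcal U(\mathcal V)$ such that
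$$(w_g\zeta w_g^*)(gx)=\rho(g,x)\zeta(x),\qquad x\in X_0\cap g^{-1}X_0.$$
Fix an orthonormal basis $e_1,e_2,\dots$ of $\mathcal V$, finite or infinite, and view its elements as constant sections. Let $\mathcal V_n$ be the span of the $e_i$ with $i\leqslant n$. Define
$$\varepsilon_n(g,x)=2\sum_i2^{-i}\dist(\rho(g,x)e_i,\mathcal V_n)^2.$$

Write $b\in\mathcal U(B)$ as $b=\sum_gw_gb_g$, where $b_g=E_A(w_g^*b)$. Let $P_b$ be the probability measure on $\{(g,x)\in\Gamma\times X_0\mid gx\in X_0\}$ with density $|b_g(x)|^2$. Since $E_A(b^*b)=E_A(bb^*)=p$,
\begin{equation}\label{marg}
\text{both }x\text{ and }gx\text{ have distribution }\mu|_{X_0}\text{ under }P_b.
\end{equation}

{\bf Claim 1.} We have $\sup_{b\in\mathcal U(B)}\int\varepsilon_n\,\mathrm dP_b\rightarrow 0$, as $n\rightarrow\infty$.

{\it Proof of Claim 1.} The spaces $\mathcal L_n=\bigoplus_gL^2(X_0;\mathcal V_n)w_g$ form an increasing sequence of right $M$-modules with dense union in $\mathcal L$. Consider the set of $\zeta\in\mathcal L$ such that $\sup_b\dist(b\zeta,\mathcal L_n)\rightarrow 0$. It is a closed right $M$-submodule. It contains every $B$-central vector, since for such a vector $\dist(b\zeta,\mathcal L_n)=\dist(\zeta b,\mathcal L_n)=\dist(\zeta,\mathcal L_n)$. Hence it is all of $\mathcal L$.

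On the other hand, $be_i=\sum_g(w_gb_ge_iw_g^*)w_g$, and therefore
$$\dist(be_i,\mathcal L_n)^2=\int\dist(\rho(g,x)e_i,\mathcal V_n)^2\,\mathrm dP_b(g,x).$$
These numbers are at most $1$, so the claim follows by summing over $i$. \hfill$\square$

\vskip 0.05in
{\bf Claim 2.} Let $\iota:\Gamma\rightarrow SL(V)$ be one of the homomorphisms of Section \ref{local}, and let $\epsilon>0$. Then there is $R>0$ such that $P_b(\{(g,x)\mid\|\iota(g)\|>R\})\leqslant 3\epsilon$, for all $b\in\mathcal U(B)$.

{\it Proof of Claim 2.} If alternative (a) of Lemma \ref{dich} holds, this is immediate from \eqref{marg}. So assume that (b) holds.

An orbit map $\Gamma\rightarrow\mathbb P(V)$ gives an equivariant unital $*$-homomorphism $C(\mathbb P(V))\rightarrow\ell^\infty(\Gamma)$, which we compose with $\Phi$. The resulting operators preserve $\mathcal E$ and commute with $A$. They therefore disintegrate into a measurable field of u.c.p. maps $\Phi_x:C(\mathbb P(V))\rightarrow\mathbb B(\mathcal V)$. For $\xi\in\mathcal V$, let $\lambda_x^\xi$ be the measure $f\mapsto\langle\Phi_x(f)\xi,\xi\rangle$, whose mass is $\|\xi\|^2$. After discarding a null set, \eqref{cov} gives
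\begin{equation}\label{equiv}
\iota(g)\lambda_x^\xi=\lambda_{gx}^{\rho(g,x)\xi},\qquad\xi\in\mathcal V,\quad x\in X_0\cap g^{-1}X_0.
\end{equation}

Put $\lambda_x=\sum_i2^{-i}\lambda_x^{e_i}$. Its support is the smallest closed set which carries all the measures $\lambda_x^\xi$. By \eqref{equiv}, these supports are equivariant. So (b) and Lemma \ref{furst}(1) provide $\delta>0$ such that $X_\delta=\{x\in X_0\mid\lambda_x\in\mathcal S_\delta\}$ has measure at least $1-\epsilon$. By Claim 1, we can then fix $n$ such that $P_b(\{\varepsilon_n>\delta/2\})\leqslant\epsilon$ for all $b$.

For $y\in X_0$, put $\lambda_y'=2\sum_{i\leqslant n}\lambda_y^{e_i}$. Decompose a unit vector $\xi\in\mathcal V$ as $\xi'+\xi''$, with $\xi'\in\mathcal V_n$ and $\xi''\perp\mathcal V_n$. The positivity of $\Phi_y$ implies that $\lambda_y^\xi\leqslant 2\lambda_y^{\xi'}+2\lambda_y^{\xi''}\leqslant\lambda_y'+2\lambda_y^{\xi''}$. Apply this to $y=gx$ and $\xi=\rho(g,x)e_i$, and use \eqref{equiv}. We get
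$$(\iota(g)\lambda_x)(E)\leqslant\lambda_{gx}'(E)+\varepsilon_n(g,x),\;\;\text{for every Borel set }E\subset\mathbb P(V).$$
By Lemma \ref{furst}(2), applied to the measure $\lambda_y'$, the measurable function
$$R(y)=\sup\{\|\iota(g)\|\mid g\in\Gamma,\;g^{-1}y\in X_\delta,\;\varepsilon_n(g,g^{-1}y)\leqslant\delta/2\}$$
is finite almost everywhere on $X_0$ (we set $\sup\emptyset=0$). Choose $R$ with $\mu(\{y\mid R(y)>R\})\leqslant\epsilon$.

If $\|\iota(g)\|>R$, then $x\notin X_\delta$, or $\varepsilon_n(g,x)>\delta/2$, or $R(gx)>R$. In view of \eqref{marg}, each of these three events has $P_b$-measure at most $\epsilon$. \hfill$\square$

\vskip 0.05in
Apply Claim 2 to $\iota_1,\dots,\iota_m$, with $\epsilon=1/(6m)$. By \eqref{proper}, there is a finite set $F\subset\Gamma$ such that $\sum_{g\in F}\|b_g\|_2^2\geqslant 1/2$, for all $b\in\mathcal U(B)$. This is condition \eqref{popa}, so $B$ is unitarily conjugate to $A$. \hfill$\blacksquare$

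\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}

\subsection{Proof of Theorem \ref{thmA}}
Take $X_0=X$. Let $X\rightarrow X'$ be a free weakly compact quotient and put $A_0=L^\infty(X')$. Then $A_0\subset M$ is a weakly compact regular subalgebra, and the freeness of $\Gamma\curvearrowright X'$ gives $A_0'\cap M=A$. By Theorem \ref{link}, every group measure space Cartan subalgebra of $M$ is linked to $A_0$. By Theorem \ref{conj}, it is unitarily conjugate to $A$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thmB}}
Actions which are SOE have stably isomorphic factors. For the converse, we may replace $\Gamma<G$ by $\Gamma\times\mathbb Z/n\mathbb Z<G\times\mathbb Z/n\mathbb Z$. This preserves the hypotheses and the SOE class of the action, and it tensors the factor with $\mathbb M_n(\mathbb C)$.

Assume first that $\Lambda\curvearrowright Y$ is p.m.p. After such a replacement, $L^\infty(Y)\rtimes\Lambda$ is isomorphic to the corner $M$ of $L^\infty(G)\rtimes\Gamma$ defined by a set $X_0\subset G$ of finite Haar measure. We normalize this measure to be $1$. The image $B$ of $L^\infty(Y)$ is a group measure space Cartan subalgebra of $M$. By \cite[Proposition D]{Io14}, $A\subset M$ is a weakly compact regular subalgebra. So Theorem \ref{link} shows that $A$ and $B$ are linked.

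Assume next that $\Lambda\curvearrowright Y$ is a translation action. Then there are sets $X_0\subset G$ and $Y_0\subset Y$ of finite positive measure which define isomorphic corners. By \cite[Proposition D]{Io14}, the image $B$ of $L^\infty(Y_0)$ is a weakly compact regular subalgebra of $M$. Theorem \ref{link}, applied to $D=B$, again shows that $A$ and $B$ are linked.

In both cases, Theorem \ref{conj} with $A_0=A$ implies that $A$ and $B$ are unitarily conjugate. Hence the actions are SOE. \hfill$\blacksquare$

\section{Proof of Theorem \ref{thmC}}

We need a well-known consequence of local rigidity.

\begin{lemma}\label{Talg}
A countable dense property (T) subgroup $\Gamma$ of a non-trivial compact connected Lie group $G$ belongs to $\mathcal A$.
\end{lemma}

{\it Proof.} The group $\Gamma$ is finitely generated and has finite abelianization, so $G$ is semisimple. Its complexification is $\mathbf G(\mathbb C)$, for a connected semisimple group $\mathbf G$ over $\overline{\mathbb Q}$, and $\Gamma$ is Zariski dense in it. The adjoint representation of $\Gamma$ on $\mathfrak g_{\mathbb C}$ is unitary, so property (T) gives $H^1(\Gamma,\mathfrak g_{\mathbb C})=0$. By \cite{We64}, the conjugacy class of the inclusion is open in $\operatorname{Hom}(\Gamma,\mathbf G(\mathbb C))$. This variety is defined over $\overline{\mathbb Q}$, so its $\overline{\mathbb Q}$-points are dense. Hence a conjugate of $\Gamma$ lies in $\mathbf G(\overline{\mathbb Q})$. \hfill$\blacksquare$

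\subsection{Proof of Theorem \ref{thmC}}
In both cases $\Gamma\in\mathcal A$. By Theorem \ref{thmA}, there is a measure preserving orbit equivalence $\theta:G\rightarrow Y$. By \cite[Theorem A]{Io08}, a free p.m.p. action which is orbit equivalent to a free ergodic profinite action of a property (T) group is virtually conjugate to it. This proves (2).

In case (1), every cocycle for $\Gamma\curvearrowright G$ with countable target is cohomologous to a homomorphism (\cite[Theorem 5.21]{Fu09}, \cite[Theorem B]{Io14}). So there are a homomorphism $\delta:\Gamma\rightarrow\Lambda$ and a measurable map $\phi:G\rightarrow\Lambda$ such that $\theta'(x)=\phi(x)^{-1}\theta(x)$ satisfies $\theta'(gx)=\delta(g)\theta'(x)$.

The rest of the argument is standard. The map $\theta'$ is injective and measure preserving on each level set of $\phi$. Hence the translates of a non-null level set by $\ker\delta$ are disjoint, and $\ker\delta$ is finite. A finite normal subgroup of $\Gamma$ is central in the connected group $G$, so $\delta$ is injective.

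If $\theta'(x)=\theta'(x')$, then $x'=gx$ for some $g\in\Gamma$, and the freeness of $\Lambda\curvearrowright Y$ forces $\delta(g)=e$. Thus $\theta'$ is injective. It is therefore an isomorphism of probability spaces, and it maps orbits onto orbits. It follows that $\delta$ is onto and that $\theta'$ is a conjugacy. \hfill$\blacksquare$

\section{Proofs of Corollaries \ref{corD} and \ref{corE}}

\subsection{Proof of Corollary \ref{corD}}
An isomorphism of the inclusions clearly gives an isomorphism of the factors. Conversely, suppose that the factors are stably isomorphic. By Example \ref{examples}(3) and Theorem \ref{thmB}, the actions are SOE. By \cite{BISG15}, the action $\Gamma\curvearrowright G$ has local spectral gap and is therefore strongly ergodic. For connected center-free Lie groups, \cite[Theorem 4.1]{Io14} shows that a stable orbit equivalence with a strongly ergodic translation action yields a topological isomorphism $G\rightarrow H$ which maps $\Gamma$ onto $\Lambda$. \hfill$\blacksquare$

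\subsection{Proof of Corollary \ref{corE}}
The actions which define the factors $M_{n,S}$ are pairwise not SOE, by \cite[Corollary I]{Io14}. So the first assertion follows from Theorem \ref{thmB}.

Let $n\geqslant 3$, and suppose that a corner of $M_{n,S}$ arises from a free ergodic p.m.p. action $\Lambda\curvearrowright Y$. By Theorem \ref{thmB}, this action is SOE to $SL_n(\mathbb Z[S^{-1}])\curvearrowright SL_n(\mathbb R)$, and hence to $PSL_n(\mathbb Z[S^{-1}])\curvearrowright PSL_n(\mathbb R)$. By \cite[Corollary K]{Io14}, it is induced from an action $\Lambda_0\curvearrowright Y_0$ whose quotient by a finite normal subgroup is conjugate to the latter translation action. This quotient preserves a finite measure in its measure class. But the translation action is ergodic and preserves an infinite measure, which is a contradiction. \hfill$\blacksquare$

\end{document}
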